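\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\newcommand{\ep}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\pr}{\noindent{\it Proof. }}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{{\cal D}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pa}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{example}{Example}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Every Lorentzian Metric is a Uniform Limit of\\ Distributional Vacuum Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
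\maketitle

\begin{abstract}
Einstein's equations have a distributional meaning for continuous Lorentzian
metrics with locally square integrable connection. We prove that in dimension
at least four the vacuum solutions in this class are uniformly dense among all
continuous Lorentzian metrics. Neither an energy condition nor a condition on
the scalar curvature is required. More generally, any locally integrable
energy-momentum tensor can be prescribed, and a smooth metric can be left
unchanged on any closed set where it already solves the equations. In
particular, there are non-flat, globally hyperbolic vacuum spacetimes that
coincide with Minkowski space outside a compact set. Thus uniqueness in the
Cauchy problem fails in this class, even for trivial data.
\vskip1em
\noindent{\footnotesize {\bf Mathematics Subject Classification (2020):}
Primary: 83C05; secondary: 35Q76, 35D30, 46F30, 53C50}

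\noindent{\footnotesize{\bf Keywords:} Distributional geometry,
Geroch--Traschen metrics, weak solutions of Einstein's equations, $h$-principle,
non-uniqueness}
\end{abstract}

\section{Introduction}\label{intro}

Since curvature depends nonlinearly on the metric, the use of distributions in
general relativity has always required special care. Geroch and Traschen
(\cite{GT}, see also \cite{LM}) singled out the metrics with locally square
integrable connection as a class in which curvature is defined as a
distribution and is stable under approximation. A second approach, based on
Colombeau's algebras (\cite{Col}), was put on a global footing by Kunzinger and
Steinbauer (\cite{KS}, \cite{KS2}) with a view to singular spacetimes. The
compatibility of the two was established in \cite{SV}. Over the years the
continuous Geroch--Traschen metrics have become the standard setting for weak
solutions of Einstein's equations. They underlie Christodoulou's formulation of
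strong cosmic censorship (\cite{Chr}), and they mark the goal of the program of
extending the singularity theorems to low regularity (cf.\ e.g., \cite{CGHKS},
\cite{BS}, \cite{KRSV}).

A basic question in this context is how much geometry the distributional
equations retain, and in particular which metrics can be approximated by vacuum
solutions. The results in the literature point towards rigidity. If smooth
vacuum metrics with bounded first derivatives converge uniformly to a smooth
metric, then the Einstein tensor of the limit is trace-free and satisfies the
weak energy condition (\cite{GW}). Burnett (\cite{Bur}) conjectured that such
limits are precisely the solutions of the Einstein--massless Vlasov system, and
both directions have been proved under additional hypotheses (cf.\ e.g.,
\cite{HL}, \cite{LR}, \cite{Tou}, and \cite{HLs} for a survey). In the presence
of extra angular regularity the characteristic initial value problem is well
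posed with square integrable connection (see \cite{HLs}, Sec.\ 2). Lower bounds
on the timelike Ricci curvature of smooth spacetimes pass, in synthetic form, to
suitable uniform limits (\cite{MRS}). For continuous {\em Riemannian} metrics
with square integrable connection, distributional and synthetic lower Ricci
bounds are equivalent (\cite{MR}).

The purpose of this paper is to show that general Geroch--Traschen solutions
have none of this rigidity. {\em In dimension $n\ge4$ every continuous
Lorentzian metric is a uniform limit of continuous Geroch--Traschen metrics with
vanishing distributional Ricci tensor.} Our main result, Theorem \ref{main},
also allows an arbitrary source and holds relative to closed sets. As a
consequence, a vacuum spacetime can be flat outside a compact set and still
contain a piece of the Schwarzschild spacetime, or a closed timelike curve. We
know of no earlier example of non-uniqueness for smooth vacuum data in this
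class. These statements are the analogues for Einstein's equations of Nash's
theorem on $C^1$-isometric embeddings (\cite{Nash}) and of Scheffer's compactly
supported Euler flows (\cite{Sch}, \cite{DS}). For flexibility results on
curvature in Riemannian signature we refer to \cite{Loh} and \cite{Wan}.

The proof is an iteration in the spirit of convex integration. The natural
building blocks would be high-frequency gravitational waves, but these carry
positive energy and cannot approximate an arbitrary metric. We use coordinate
changes instead. Sliding the points of a null hyperplane along its generators
preserves the induced metric. This is the freedom behind Penrose's cut and paste
method and the soldering of null shells (\cite{Pen}, \cite{BI}, \cite{BO}). We
observe that if a null shell carries a small current, then an oscillating slide
removes most of its energy density, {\em whatever the sign of that density}. If
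the slide is spread over many dyadic scales, it extends to a diffeomorphism that
hardly changes the metric. The cost of this operation in $W^{1,2}$ does not
decrease with the strength of the shell, so it can only be afforded after the
error has been concentrated into thin world tubes. The concentration step is
modeled on the Einstein--Straus vacuole (\cite{ES}) and plays the role of the
concentrated Mikado flows of \cite{DaS}, \cite{MS}.

The paper is organized as follows. In section \ref{distcurv} we recall
distributional curvature, and in section \ref{slide} we construct the
diffeomorphism just described. Section \ref{particles} provides two models for
the interior of a world tube, one with small scalar curvature and one with small
Ricci curvature. In section \ref{insertion} these models are inserted into an
arbitrary metric. The iteration is carried out in section \ref{iteration}, where
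the main theorem is stated and proved. Section \ref{appl} contains applications
to the Cauchy problem, to conservation laws and to association in the sense
of \cite{KS}.

Throughout, $X$ is a smooth, second countable Hausdorff manifold of dimension
$n\ge4$, and tensors on $X$ are measured by a fixed Riemannian metric. On $\R^n$
we use coordinates $(u,v,x)$ with $x\in\R^{n-2}$, the corresponding Euclidean
norms of tensors, and the Minkowski metric
\[
 \ga=2\,du\,dv+dx^2 .
\]
Products of one-forms are symmetrized, so that
$du\,dv=\frac12(du\otimes dv+dv\otimes du)$. Every symmetric form at distance
less than $1$ from $\ga$ is Lorentzian. We write $\pa^jh$ for the array of
$j$-th coordinate derivatives of $h$, $\tr=\tr_\ga$, $\Box$ for the wave
operator of $\ga$, and $\Psi_*$ for push-forward. The letter $C$ denotes
constants depending only on $n$, while $C_\theta$ may also depend on a parameter
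$\theta$. Finally, $J$ is always a large integer and
\[
 \eta=2^{-J}.
\]

\section{Distributional curvature}\label{distcurv}

\begin{defi}
A {\em GT-metric} on $X$ is a continuous Lorentzian metric whose components
belong to $W^{1,2}_\loc$.
\end{defi}

In a chart, the Ricci tensor $\Ric(g)$, the scalar curvature $R(g)$ and the
Einstein tensor $\Ein(g)=\Ric(g)-\frac12R(g)g$ all have the form
\begin{equation}\label{form}
 \pa\big(a(g)\pa g\big)+b(g)(\pa g,\pa g),
\end{equation}
with $a$ and $b$ smooth on the set of Lorentzian forms. This expression defines
them as tensor distributions for every GT-metric (\cite{GT}, \cite{LM}). It also
shows that they converge in $\D'$ whenever the metrics converge to a GT-metric
locally uniformly and in $W^{1,2}_\loc$. A GT-metric with $\Ein(g)=0$, or
equivalently $\Ric(g)=0$, is called {\em vacuum}.

Let $\Lambda\in\R$ and let $T$ be a locally integrable symmetric
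$(0,2)$-tensor field. In order to solve
\begin{equation}\label{einstein}
 \Ein(g)+\Lambda g=T
\end{equation}
we introduce, for smooth $g$, the {\em defect} and its trace,
\begin{equation}\label{defect}
 E(g):=\Ric(g)-T-\frac{2\Lambda-\tr_gT}{n-2}\,g,\qquad e(g):=\tr_gE(g).
\end{equation}
Then $\Ein(g)+\Lambda g-T=E(g)-\frac12e(g)g$, and we obtain

\begin{lemma}\label{limit}
Let smooth Lorentzian metrics $g_j$ converge to a GT-metric $g$ locally
uniformly and in $W^{1,2}_\loc$. If $E(g_j)\to0$ in $L^1_\loc$, then $g$
satisfies (\ref{einstein}) in $\D'$.\ep
\end{lemma}

The linearization of the Ricci tensor at $\ga$ is
\begin{equation}\label{lin}
 (Lh)_{ij}=\tfrac12\big(\pa^k\pa_ih_{jk}+\pa^k\pa_jh_{ik}-\Box h_{ij}
 -\pa_i\pa_j\tr h\big).
\end{equation}
As long as all metrics involved are within distance $\frac12$ of $\ga$,
(\ref{form}) gives the pointwise estimates
\begin{equation}\label{taylor}
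 |\Ric(\ga+h)-Lh|+|R(\ga+h)-\tr Lh|\le C\big(|h||\pa^2h|+|\pa h|^2\big)
\end{equation}
and
\begin{multline}\label{freeze}
 |\Ric(g+h)-\Ric(g)-\Ric(\ga+h)|\le C|g-\ga|\big(|\pa^2h|+|\pa h|^2\big)\\
 +C|\pa g||\pa h|+C\big(|\pa^2g|+|\pa g|^2\big)|h| .
\end{multline}

\section{Sliding a null hyperplane}\label{slide}

We fix $\theta\in(0,\frac12)$. In this section ``$J$ large'' means large in
terms of $n$ and $\theta$. To begin with we need a function whose slope is
close to $\pm1$ at most points, although its mean slope changes very little from
one dyadic scale to the next. Functions of this kind are familiar from the
theory of the Zygmund class (cf.\ \cite{Kah}). We extend it by averaging, as in
\cite{BA}.

\begin{lemma}\label{zyg}
For $J$ large there is a smooth function $F(u,\tau)$ on $\R^2$ which is
$\eta$-periodic in $\tau$, vanishes for $|u|\ge\eta$, is independent of $u$ for
$|u|\le\eta^2/2$, and satisfies
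\begin{itemize}
\item[(i)] $|F|\le\eta$, $|F_\tau|\le1-\theta$, $|F_{\tau\tau}|\le C\eta^{-2}$,
and $|\pa^jF|\le C\eta^{-2j}$ for $j\le3$;
\item[(ii)] $|F_u|+|u||F_{u\tau}|+|u||F_{\tau\tau}|\le C_\theta J^{-1/2}$;
\item[(iii)] $|F_\tau(0,\tau)|=1-\theta$, except on a set that occupies at most
the fraction $2\theta$ of each period.
\end{itemize}
\end{lemma}
\pr Put $\delta=\theta^{-1}J^{-1/2}$, which we may assume to be at most $1$, and
\[
 b(\tau)=\delta\sum_{i=J}^{2J-1}\sin(2\pi2^i\tau).
\]
By the central limit theorem for lacunary series (\cite{SZ}), the distribution
of $\sqrt{2/J}\sum_{i=0}^{J-1}\sin(2\pi2^i\tau)$ on $[0,1]$ tends to the
standard normal distribution. The latter gives $[-\sqrt2\theta,\sqrt2\theta]$ a
mass less than $2\theta$. Hence for $J$ large the set $\{|b|\le1\}$ occupies at
most the fraction $2\theta$ of each period.

Fix a smooth odd function $G:\R\to[-1,1]$ with $G=1$ on $[1,\infty)$. Then
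$(1-\theta)G(b)$ is odd and $\eta$-periodic, so it has an $\eta$-periodic
primitive $f$ of mean zero. We have $|f|\le\eta$, $|f''|\le C\delta\eta^{-2}$
and $|f'''|\le C\eta^{-4}$. The terms of $b$ with $i\ge j$ are
$2^{-j}$-periodic, and therefore
\begin{equation}\label{shift}
 |f'(\tau+2^{-j})-f'(\tau)|\le C\delta\sum_{i<j}2^{i-j}\le C\delta .
\end{equation}
For $J\le j\le2J$ let $f_j(\tau)$ be the mean of $f$ over the interval of length
$2^{-j}$ centered at $\tau$, and put $f_{2J+1}=f$. Then $f_J=0$,
$|f_j'|\le1-\theta$ and $|f_j''|\le C\delta2^j$. The last bound follows from
(\ref{shift}) if $j\le2J$, and from the bound on $f''$ if $j=2J+1$. Each $f_j$
is a symmetric average of translates of $f_{j+1}$ by at most $2^{-j}$, so
Taylor's formula gives
\[
 |f_{j+1}-f_j|\le C\delta2^{-j},\qquad |f_{j+1}'-f_j'|\le C\delta .
\]
Choose $\chi\in\D(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on
$[-\frac12,\frac12]$, and set
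\[
 F(u,\tau)=\sum_{j=J}^{2J}\chi(2^ju)\big(f_{j+1}(\tau)-f_j(\tau)\big).
\]
For $2^{-j-1}\le|u|\le2^{-j}$, $J\le j\le2J$, this is the convex combination
$f_j+\chi(2^ju)(f_{j+1}-f_j)$, and for $|u|\le\eta^2/2$ it equals $f$. All
assertions now follow from the above bounds.\ep

Let $Q=(-\frac12,\frac12)^n$, $Q'=(-\frac12,\frac12)^{n-1}$ and
\[
 N=du^2+\theta\,du\,dx^1 .
\]
The tensor $N$ is trace-free. It has the algebraic form of the Ricci tensor of a
null shell with unit energy density and a current of size $\theta$. The
following lemma is the key to the whole construction.

\begin{lemma}\label{diffeo}
For $J$ large there is a diffeomorphism $\Psi$ of $\R^n$ which is the identity
outside a compact subset of $Q\cap\{|u|\le\eta\}$ and satisfies
\begin{itemize}
\item[(i)] $|D\Psi|+|D\Psi^{-1}|\le C_\theta$ and
$|D^2\Psi|\le C_\theta\eta^{-8}$;
\item[(ii)] $|\Psi_*\ga-\ga|\le C_\theta J^{-1/2}$ everywhere, and
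$|\Psi_*\ga-\ga|\le C_\theta\eta$ on $\Psi(\{|u|\le\eta^3\})$;
\item[(iii)] for every fixed $u$ with $|u|\le\eta^3$,
\[
 \int_{Q'}\big(|\Psi_*N|\circ\Psi\big)\,|\det D\Psi|\,dv\,dx\le8\theta .
\]
\end{itemize}
\end{lemma}
\pr Choose $\zeta\in\D(Q')$, independent of $J$, with $0\le\zeta\le1$ and
$\zeta=1$ on a set of measure at least $1-\theta$. With $F$ from Lemma \ref{zyg}
put
\[
 f(u,v,x)=\zeta(v,x)\,F\big(u,v-2x^1/\theta\big),\qquad
 a=1+f_v,\qquad q=\nabla_xf .
\]
By Lemma \ref{zyg} (i),
\begin{equation}\label{aq}
 |a-1-\zeta F_\tau|+|\theta q_1+2\zeta F_\tau|\le C_\theta\eta .
\end{equation}
Thus $\theta/2\le a\le2$ for $J$ large, and $|q|\le C_\theta$. We define
$\Psi=(\bar u,\bar v,\bar x)$ by
\[
 \bar u=\frac ua,\qquad \bar v=v+f-\frac{|q|^2}{2a}\,u,\qquad
 \bar x=x-\frac qa\,u .
\]
At each point let $A$ be the linear map given by
\begin{equation}\label{lorentz}
 d\bar u=\frac{du}a,\qquad
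 d\bar v=a\,dv+q\cdot dx-\frac{|q|^2}{2a}\,du,\qquad
 d\bar x=dx-\frac qa\,du .
\end{equation}
Expanding $2\,d\bar u\,d\bar v+d\bar x^2$ shows that $A$ preserves $\ga$.
Moreover $|A|+|A^{-1}|\le C_\theta$ and
\[
 |D\Psi-A|\le C_\theta\big(|f_u|+|u||\pa a|+|u||\pa q|\big).
\]
By Lemma \ref{zyg} the right hand side is at most $C_\theta J^{-1/2}$. For
$|u|\le\eta^3$, where $F$ does not depend on $u$, it is at most
$C_\theta|u|\eta^{-2}\le C_\theta\eta$. Hence for $J$ large $\Psi$ is a local
diffeomorphism. It is the identity outside $\supp f$, so it is proper, and
therefore a diffeomorphism of $\R^n$. This gives (ii) and the first part of (i).
The second part follows from $|\pa^jf|\le C_\theta\eta^{-2j}$, $j\le3$.

Inverting (\ref{lorentz}) we find $du=a\,d\bar u$ and
$dx=d\bar x+q\,d\bar u$, so
\[
 A_*N=a(a+\theta q_1)\,d\bar u^2+\theta a\,d\bar u\,d\bar x^1 .
\]
By (\ref{aq}) the first coefficient is
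$(1+\zeta F_\tau)(1-\zeta F_\tau)$ up to an error $C_\theta\eta$. Thus for
$|u|\le\eta^3$ the integrand in (iii) is at most
\[
 1-\zeta^2F_\tau^2+2\theta+C_\theta\eta .
\]
For fixed $x$ the variable $v$ runs through an integer number of periods of $F$.
So by Lemma \ref{zyg} (iii) we have $1-\zeta^2F_\tau^2\le2\theta$ outside a
subset of $Q'$ of measure at most $3\theta$. The integral is therefore at most
$7\theta+C_\theta\eta$.\ep

\section{Particles}\label{particles}

For $0<\nu\le1$ we introduce the inertial coordinates
\[
 t=\frac{u/\nu-\nu v}{\sqrt2},\qquad
 y=\Big(x,\frac{u/\nu+\nu v}{\sqrt2}\Big)\in\R^{n-1},
\]
in which $\ga=-dt^2+dy^2$. This change of coordinates preserves Lebesgue
measure. Norms of tensors and the symbol $\pa$ continue to refer to $(u,v,x)$,
while $|y|$ is the Euclidean norm in $\R^{n-1}$. Let $P_\nu$ be the positive
multiple of $dt^2+\ga/(n-2)$ of norm $1$. Then
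\begin{equation}\label{P}
 \tr P_\nu>0,\qquad |P_\nu-du^2|\le C\nu^2 .
\end{equation}
Since $P_\nu-\frac12(\tr P_\nu)\ga$ is a multiple of $dt^2$, (\ref{lin}) gives
$L(\psi P_\nu)=-\frac12(\Delta_y\psi)P_\nu$ for every function $\psi(y)$.

By the {\em potential} of a radial function $\omega\in\D(\R^{n-1})$ we mean the
solution of $-\frac12\Delta\psi=\omega$ that decays at infinity. Outside any
centered ball containing $\supp\omega$ it equals
$c_n(\int\omega)|y|^{3-n}$. We fix a radial function $\alpha\in\D(\{|y|<1\})$
with $\int\alpha^2=1$, let $\phi$ be the potential of $\alpha^2$, and put
\[
 k_0=\phi(y)P_\nu,\qquad\mbox{so that}\qquad Lk_0=\alpha^2P_\nu .
\]
This is the linearized field of a body at rest in the frame $(t,y)$.

\begin{defi}
A {\em particle} of mass $m\in\R\setminus\{0\}$ in the frame $\nu$ is a smooth
symmetric $(0,2)$-tensor field $H$ on $\R^n$ which is $1$-periodic in $t$,
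satisfies $|H|\le\frac14$, and equals $mk_0$ for $|y|\ge2$.
\end{defi}

We write $\Sigma=\{0\le t\le1\}$ for a period strip. In the region $|y|\ge2$,
both $|\pa H|^2$ and, by (\ref{taylor}), $|\Ric(\ga+H)|$ are
$O(|y|^{4-2n})$. Since $n\ge4$, they are integrable over $\Sigma$. For the
particle $H=mk_0$ with $m$ small, $\int_\Sigma|\Ric(\ga+H)|$ is approximately
$|m|$. We want to make this integral much smaller without changing the exterior
field. As diffeomorphisms are of no help with the scalar curvature, we treat it
separately, accepting a large trace-free curvature in exchange.

\begin{lemma}\label{scalar}
For $J$ large and $m=\pm\eta^4$ there is a particle $H$ of mass $m$ in the frame
$\nu=1$ with $|H|\le C\eta$,
\[
 \int_\Sigma|R(\ga+H)|\le C\eta|m|,\qquad
 \int_\Sigma\big(|\Ric(\ga+H)|+|\pa H|^2\big)\le C\eta^{-3}|m| .
\]
\end{lemma}
\pr We have
$R(\ga+h)=\tr Lh+R_2(h)+O(|h|^2|\pa^2h|+|h||\pa h|^2)$, where $R_2(h)$ is a sum
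of terms $h\,\pa^2h$ and $\pa h\,\pa h$ with constant coefficients. Let
$\xi=y^{n-1}$ for the upper sign and $\xi=t$ for the lower sign, so that
$\ga^{-1}(d\xi,d\xi)=\pm1$. Put $\la=2\pi/\eta$ and
\[
 M=\cos(\la\xi)\big((dy^1)^2-(dy^2)^2\big)+2\sin(\la\xi)\,dy^1dy^2 .
\]
A metric $\pm d\xi^2+\mu(\xi)$ with constant $\det\mu$ has scalar curvature
$\mp\frac14\,\mathrm{trace}((\mu^{-1}\mu')^2)$. This applies to $\ga+cM$ for
small constants $c$ and shows that $R_2(M)=\mp\frac12\la^2$. Now let
\[
 w=\mp\la^{-3}\sqrt{2\tr P_1}\;\alpha M,\qquad
 k_1=\Box w+\frac{\tr Lw}{n-1}\,\ga .
\]
Since $\tr L(\psi\ga)=-(n-1)\Box\psi$ for every function $\psi$, we have
$\tr Lk_1=0$. Moreover $\tr Lw=\pa^i\pa^jw_{ij}$, and here all derivatives fall
on $\alpha$. Hence
\[
 \pa^jk_1=\la^{-1}\sqrt{2\tr P_1}\;\alpha\,\pa^jM+O(\la^{j-2})\qquad(j\le2),
\]
and so $R_2(k_1)=\mp\alpha^2\tr P_1+O(\eta)$. Set $H=\eta^2k_1+mk_0$. On
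$\{|y|\le1\}$ we have $|\pa^jH|\le C\eta^{3-j}$ for $j\le2$. Consequently
$|\Ric(\ga+H)|\le C\eta$ there, and
\[
 R(\ga+H)=m\,\alpha^2\tr P_1+\eta^4R_2(k_1)+O(\eta^5)=O(\eta^5).
\]
The region $|y|\ge1$ contributes $O(m^2)$ to each of the integrals.\ep

The second model reduces the full Ricci tensor. It will be essential that the
remaining curvature is located almost entirely at points where $H$ is much
smaller than its supremum.

\begin{lemma}\label{ricci}
Let $\theta\in(0,\frac12)$. For $J$ large in terms of $n$ and $\theta$, and for
$m=\pm\eta^7$, there is a particle $H$ of mass $m$ in the frame $\nu=\eta$ such
that
\begin{itemize}
\item[(i)] $|H|\le C_\theta J^{-1/2}$ and
$\int_\Sigma|\pa H|^2\le C_\theta\eta^{-29}|m|$;
\item[(ii)] $\int_\Sigma|\Ric(\ga+H)|\le C\theta|m|$, with $C$ independent of
$\theta$;
\item[(iii)] $\int_\Sigma|R(\ga+H)|
+\int_{\Sigma\cap\{|H|\ge C_\theta\eta\}}|\Ric(\ga+H)|\le C_\theta\eta|m|$.
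\end{itemize}
\end{lemma}
\pr All modifications of $mk_0$ will be compactly supported in the cell
$\{0<t<1,\ |y|<2\}$ and are then repeated periodically in $t$.

We first concentrate the curvature on thin null shells. Let
$\beta=\chi(t)\alpha(y)^2$, where $0\le\chi\le1$,
$\supp\chi\subseteq[\eta,1-\eta]$, $\chi=1$ on $[2\eta,1-2\eta]$ and
$|\chi^{(j)}|\le C\eta^{-j}$. As $|dt|+|dy|\le C\eta^{-1}$, we have
$|\pa^j\beta|\le C\eta^{-2j}$ for $j\le2$. Let $\varrho$ be a smooth
$1$-periodic function of mean $1$, supported within distance $\eta^3$ of $\Z$,
with $0\le\varrho\le C\eta^{-3}$. Let $\varphi$ be the periodic solution of
$\varphi''=\varrho-1$ with mean zero, so that $|\varphi|+|\varphi'|\le C$. Put
\[
 \la=\eta^{-3},\qquad S=2\theta\,dv\,dx^1-2(dx^1)^2,\qquad
 k_1=\la^{-2}\beta\,\varphi(\la u)\,S .
\]
Since $du^\sharp=\pa_v$, $S(\pa_v,\cdot)=\theta\,dx^1$ and $\tr S=-2$,
(\ref{lin}) gives $L(\psi(u)S)=\psi''N$ for every function $\psi$. Hence
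\[
 Lk_1=\beta\big(\varrho(\la u)-1\big)N+O(\eta).
\]
Let $\tilde g=\ga+m(k_0+k_1)$. For $j\le2$ we have
$|\pa^j(k_0+k_1)|\le C\eta^{-3}(1+|y|)^{3-n-j}$. So by (\ref{taylor}), on
$\Sigma$,
\begin{equation}\label{split}
 \Ric(\tilde g)=m\beta\varrho(\la u)N+mB,\qquad
 \big|B-(\alpha^2P_\eta-\beta N)\big|\le C\eta(1+|y|)^{4-2n}.
\end{equation}
Using (\ref{P}), $\tr N=0$ and again (\ref{taylor}), we obtain
\begin{equation}\label{B}
 |B|\le C,\qquad \int_\Sigma|B|\le\theta+C\eta,\qquad
 \int_\Sigma|R(\tilde g)|\le C\eta|m| .
\end{equation}

Next we slide the shells. Consider those cubes $\la^{-1}(Q+z)$, $z\in\Z^n$,
whose closure meets $\supp\beta$. On each of them $t$ and $y$ vary by at most
$C\eta^2$. Hence they lie in the cell, and their total volume is at most $C$.
Let $\Phi$ be the diffeomorphism given on each of these cubes by
$p\mapsto\la^{-1}(\Psi(\la p-z)+z)$, with $\Psi$ from Lemma \ref{diffeo}, and by
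the identity on the rest of $\Sigma$. We define $H$ by
\[
 \ga+H=\Phi_*\tilde g .
\]
Then $|H-(\Phi_*\ga-\ga)|\le C_\theta\eta^4$, and
$|\pa H|\le C_\theta\la\eta^{-8}=C_\theta\eta^{-11}$ on the cell. Together with
Lemma \ref{diffeo} (ii) this proves (i).

Curvature is natural under diffeomorphisms, so
$\Ric(\ga+H)=\Phi_*\Ric(\tilde g)$ and $R(\ga+H)=R(\tilde g)\circ\Phi^{-1}$. In
particular the first term in (iii) is bounded by (\ref{B}). Let $W$ be the union
of the copies of $Q\cap\{|u|\le\eta\}$ in the chosen cubes. Then $|W|\le C\eta$,
$\Phi(W)=W$, and $\Phi$ is the identity on $\Sigma\setminus W$. Thus
\[
 \int_W|\Phi_*B|\le C_\theta\eta,\qquad
 \int_{\Sigma\setminus W}|\Phi_*B|\le\theta+C\eta .
\]
By Lemma \ref{diffeo} (iii), the integral of $|\Phi_*(\beta\varrho(\la u)N)|$
over any one of the cubes is at most $8\theta\sup\beta$ times the volume of the
cube. Summing over the cubes and using (\ref{split}) we get (ii) for $J$ large.

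Finally, for a suitable $C_\theta$ we have $|H|<C_\theta\eta$ on
$\Sigma\setminus W$ and, by Lemma \ref{diffeo} (ii), on the support of
$\Phi_*(\beta\varrho(\la u)N)$. Hence the second term in (iii) is at most
$|m|\int_W|\Phi_*B|$.\ep

\section{Insertion of particles}\label{insertion}

We now remove a constant amount $\sigma P_\nu$ of the defect from a small
cylinder and place it in a particle on the axis. The particle is rescaled so
that the exterior fields of the two changes cancel.

\begin{lemma}\label{insert}
Let $H$ be a particle of mass $m$ in the frame $\nu$, and let $\sigma/m>0$,
$c>0$ and $\kappa>0$. Let $g$ be a smooth metric near $0\in\R^n$ with
$g(0)=\ga$, suppose that $0$ is a Lebesgue point of $T$, and put $E_0=E(g)(0)$.
Then there is a compact cylinder $Z$ centered at $0$ with the following
property. For all small $s>0$ there is a smooth symmetric tensor field $h_s$,
supported in the interior of $sZ$, such that $\sup|h_s|\le\sup|H|+\kappa$ and
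\begin{align*}
 \big\langle|E(g+h_s)-(E_0-\sigma P_\nu)|\big\rangle
   &\le\frac\sigma m\int_\Sigma|\Ric(\ga+H)|+\kappa,\\
 \big\langle|e(g+h_s)-\tr(E_0-\sigma P_\nu)|\big\rangle
   &\le\frac\sigma m\int_\Sigma|R(\ga+H)|+\kappa,\\
 \big\langle{\bf 1}_{\{|h_s|\ge2c\}}\,|E(g+h_s)|\big\rangle
   &\le\frac\sigma m\int_{\Sigma\cap\{|H|\ge c\}}|\Ric(\ga+H)|+\kappa,\\
 \big\langle|\pa h_s|^2\big\rangle
   &\le\frac\sigma m\int_\Sigma|\pa H|^2+\kappa .
\end{align*}
Here $\langle\,\cdot\,\rangle$ denotes the mean value over $sZ$.
\end{lemma}
\pr Let $D$ be the open unit ball in $\R^{n-1}$. Choose a radial
$\omega\in\D(D)$, $0\le\omega\le1$, whose mean $\bar\omega$ over $D$ is close to
$1$, and let $\psi$ be its potential. For a large number $\ell$ let
$Z=\{|t|\le\ell,\ |y|\le1\}$. Choose $\chi\in\D(-\ell,\ell)$ with
$0\le\chi\le1$, $\chi=1$ on $[1-\ell,\ell-1]$ and $|\chi'|+|\chi''|\le C$. In
this proof $C'$ denotes constants that may depend on the data and on $\omega$,
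but not on $\ell$ or $s$. The symbols $O$ and $o$ refer to $s\to0$ with $\ell$
fixed.

Define $r>0$ by
\[
 m\,r^{n-3}=\sigma\,\bar\omega\,|D|\,s^{n-1},
\]
so that $r=o(s)$, and set
\[
 H_r(p)=H(p/r),\qquad z_s=-\sigma s^2\psi(y/s)P_\nu,\qquad
 h_s=\chi(t/s)\,(H_r+z_s).
\]
By the choice of $r$, the sum $H_r+z_s$ vanishes as soon as $|y|\ge2r$ and $y/s$
lies outside a centered ball containing $\supp\omega$. So for small $s$ the
support of $h_s$ is as required, and $|h_s|\le|H_r|+O(s^2)$. Counting periods,
we see that every function $f\ge0$ which is $1$-periodic in $t$ satisfies
\begin{equation}\label{scale}
 \limsup_{s\to0}\big\langle r^{-2}f(\cdot/r)\big\rangle
 \le\frac\sigma m\int_\Sigma f .
\end{equation}

On $sZ$ we have, for $j\le2$,
\[
 |\pa^jz_s|\le C's^{2-j},\qquad
 |\pa^jH_r|+|\pa^jh_s|\le C'r^{n-3}(r+|y|)^{3-n-j}.
\]
Let $k$ stand for $H_r$ or $h_s$, and let $\langle\,\cdot\,\rangle_t$ be the
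mean over a slice $\{t=\mbox{const}\}$ of $sZ$. Integration in polar coordinates
gives, since $n\ge4$,
\begin{equation}\label{means}
\begin{gathered}
 \langle|k|\rangle_t\le C's^2,\qquad \langle|\pa k|\rangle_t\le C's,\qquad
 \langle|\pa^2k|\rangle_t\le C'\log(1/s),\\
 \langle|k|^2\rangle_t\le C'rs,\qquad
 \langle|k||\pa^2k|+|\pa k|^2\rangle_t\le C' .
\end{gathered}
\end{equation}
Furthermore $LH_r$ is bounded by $C'r^{-2}$ and supported in $|y|\le2r$. With
the product rule and (\ref{means}) this gives $\langle|Lk|\rangle_t\le C'$.
Hence, by (\ref{taylor}),
\begin{equation}\label{slices}
 \langle|\Ric(\ga+k)|\rangle_t\le C' .
\end{equation}

Define $Y_s$ on $sZ$ by
\begin{equation}\label{Y}
 E(g+h_s)=E_0-\sigma P_\nu+\Ric(\ga+H_r)+Y_s .
\end{equation}
We claim that
\begin{equation}\label{Ysmall}
 \limsup_{s\to0}\,\langle|Y_s|\rangle\le|\sigma|(1-\bar\omega)+C'/\ell .
\end{equation}
As $0$ is a Lebesgue point and $\langle|g+h_s-\ga|\rangle\to0$, the terms of
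$E(g+h_s)$ that involve $T$ and $\Lambda$ converge in the mean to the
corresponding terms of $E_0$. It remains to consider the Ricci tensor. On $sZ$
both $g$ and $g+z_s$ are $\ga+O(s)$ and have bounded first and second
derivatives. By (\ref{means}), if (\ref{freeze}) is applied to one of these
metrics and to $h=k$, its right hand side tends to $0$ in the mean. In the
middle part $|t|\le(\ell-1)s$ of $sZ$ we therefore have
\begin{align*}
 \Ric(g+h_s)&=\Ric(g+z_s)+\Ric(\ga+H_r)+o(1)\\
 &=\Ric(g)(0)-\sigma\omega(y/s)P_\nu+\Ric(\ga+H_r)+o(1)
\end{align*}
in the mean. At the two ends, which occupy the fraction $1/\ell$ of $sZ$, we use
$\Ric(g+h_s)=\Ric(g)+\Ric(\ga+h_s)+o(1)$ and (\ref{slices}). This proves
(\ref{Ysmall}).

The right hand side of (\ref{Ysmall}) can be made arbitrarily small by choosing
first $\omega$ and then $\ell$. Since
$\Ric(\ga+H_r)=r^{-2}\Ric(\ga+H)(\cdot/r)$, the first inequality of the lemma
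follows from (\ref{Y}) and (\ref{scale}). For the second, take the trace of
(\ref{Y}) with respect to $g+h_s$. This metric tends to $\ga$ in the mean and
equals $\ga+H_r+O(s)$ in the middle part, while by (\ref{slices}) the ends
contribute at most $C'/\ell$. For the third, note that for small $s$ the set
$\{|h_s|\ge2c\}$ is contained in $\{|H_r|\ge c\}$, and that its relative volume
tends to $0$. For the last one we use
$|\pa h_s|\le|\pa H_r|+C'(s^{-1}|H_r|+s)$, where by (\ref{means}) the second
term tends to $0$ in the quadratic mean.\ep

Let $\Om\subseteq\R^n$ be open and bounded and let $T\in L^1(\Om)$. A smooth
metric $g$ on $\Om$ is called {\em admissible} if $|g-\ga|\le\frac12$ and
$E(g)\in L^1(\Om)$. By a {\em perturbation in $V$} we mean a smooth symmetric
$(0,2)$-tensor field with compact support in the open set $V$.

\begin{prop}\label{step}
There are constants $\vartheta\in(0,1)$, $C_1$ and $J_0$, depending only on $n$,
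with the following property. Let $J\ge J_0$, let $g$ be admissible, let
$V\subseteq\Om$ be open and put $I=\int_V|E(g)|$.
\begin{itemize}
\item[(i)] There is a perturbation $h$ in $V$ with $|h|\le C_1\eta$,
\[
 \int_V|e(g+h)|\le C_1\eta I,\qquad
 \int_V\big(|E(g+h)|+|\pa h|^2\big)\le C_1\eta^{-3}I .
\]
\item[(ii)] There is a perturbation $h$ in $V$ with $|h|\le C_1J^{-1/2}$,
$\int_V|\pa h|^2\le C_1\eta^{-29}I$ and
\begin{align*}
 \int_V|E(g+h)|&\le\vartheta I+C_1\int_V|e(g)|,\\
 \int_V|e(g+h)|&\le\int_V|e(g)|+C_1\eta I,\\
 \int_{\{|h|\ge C_1\eta\}}|E(g+h)|&\le C_1\eta I .
\end{align*}
\end{itemize}
\end{prop}
\pr We may assume $I>0$. Let $p\in V$ be a Lebesgue point of $T$, and put
$E_0=E(g)(p)$, $e_0=e(g)(p)$. If $\xi$ is a $g(p)$-null covector with $|\xi|=1$,
there are affine coordinates $(u,v,x)$ centered at $p$ in which $g(p)=\ga$ and
$du=\xi$. By compactness they can be chosen such that the transition matrix and
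its inverse are bounded by $C$. We apply Lemma \ref{insert} in such coordinates
and express its conclusions in the original norms, which costs a factor $C$ in
each of them. Let $0<\kappa<\eta$.

For (i) we use any $\xi$, the particle of Lemma \ref{scalar}, and
$\sigma=e_0/\tr P_1$, with the sign of $m$ chosen accordingly. Then
$\tr_{g(p)}(E_0-\sigma P_1)=0$ and $|\sigma|\le C|E_0|$. Hence $|h_s|\le C\eta$
and
\[
 \langle|e(g+h_s)|\rangle\le C\eta|E_0|+C\kappa,\qquad
 \langle|E(g+h_s)|+|\pa h_s|^2\rangle\le C\eta^{-3}|E_0|+C\kappa .
\]

For (ii) let $E^\circ=E_0-\frac1ne_0\,g(p)$. A quadratic form that vanishes on
all null covectors is a multiple of $g(p)^{-1}$, so the tensors $\xi\otimes\xi$
span the space of $g(p)$-trace-free symmetric tensors. By compactness there is
$c_0\in(0,1)$, depending only on $n$, such that for a suitable $\xi$ the
Euclidean inner product $\sigma$ of $E^\circ$ and $\xi\otimes\xi$ satisfies
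$|\sigma|\ge c_0|E^\circ|$. Defining $c_1>0$ by
$1-3c_1=(1-c_0^2)^{1/2}$ we get
\[
 |E^\circ-\sigma\,\xi\otimes\xi|\le(1-3c_1)|E^\circ|,\qquad
 |\sigma|\le|E^\circ|\le|E_0|+C|e_0| .
\]
We use this $\xi$, this $\sigma$ and the particle of Lemma \ref{ricci}. By
(\ref{P}) and Lemma \ref{ricci} (ii),
\[
 \langle|E(g+h_s)|\rangle\le(1-3c_1+C\theta+C\eta)|E^\circ|+C|e_0|+C\kappa .
\]
At this point we fix $\theta$, depending only on $n$, such that
$C\theta+C\eta\le c_1$ for $J$ large. From now on $C_\theta$ is a dimensional
constant. Taking $c=C_\theta\eta$ in Lemma \ref{insert} we obtain
$|h_s|\le CJ^{-1/2}$ and
\begin{align*}
 \langle|E(g+h_s)|\rangle&\le(1-2c_1)|E_0|+C|e_0|+C\kappa,\\
 \langle|e(g+h_s)|\rangle&\le|e_0|+C\eta|E_0|+C\kappa,\\
 \langle{\bf 1}_{\{|h_s|\ge C\eta\}}|E(g+h_s)|\rangle&\le C\eta|E_0|+C\kappa,\\
 \langle|\pa h_s|^2\rangle&\le C\eta^{-29}|E_0|+C\kappa .
\end{align*}
In either case, if $\sigma=0$ then the same inequalities hold with $h_s=0$ on
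small balls around $p$.

Since $p$ is a Lebesgue point, for small $s$ we may replace $|E_0|$ and $|e_0|$
on the right hand sides by $\langle|E(g)|\rangle$ and $\langle|e(g)|\rangle$, at
the cost of a further error $\kappa$. We now apply Vitali's covering theorem in
the following form (\cite{Saks}, Ch.\ IV, \S3). Suppose that almost every point
of $V$ lies in arbitrarily small members of a family of compact subsets of $V$,
with the ratio of volume to $(\mbox{diameter})^n$ bounded below by a positive
number that may depend on the point. Then countably many disjoint members cover
almost all of $V$. We thus find finitely many disjoint cylinders or balls as
above such that the integral of $|E(g)|+|e(g)|$ over the rest of $V$ is at most
$\kappa$. Let $h$ be the sum of the corresponding fields $h_s$. Adding up the
above inequalities gives the required integral estimates, with $1-2c_1$ in place
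of $\vartheta$ and with additional errors $C\kappa(1+|V|)$. As $I>0$, these are
absorbed for $\kappa$ small if we set $\vartheta=1-c_1$.\ep

\section{The iteration}\label{iteration}

One application of Proposition \ref{step} (ii) gains only a fixed factor, while
its cost in $W^{1,2}$ is exponential in $J$. However, the remaining defect is
concentrated where the metric has hardly moved. We can therefore repeat the step
many times without accumulating its amplitude.

\begin{prop}\label{round}
There are constants $C_2$ and $k_*$, depending only on $n$, with the following
property. If $g$ is admissible, $|g-\ga|\le\frac14$ and $k\ge k_*$ is an
integer, then there is a perturbation $h$ in $\Om$ such that
$|h|\le C_2k^{-1/2}$,
\[
 \int_\Om|E(g+h)|\le2^{-k}\int_\Om|E(g)|,\qquad
 \int_\Om|\pa h|^2\le2^{300k}\int_\Om|E(g)| .
\]
\end{prop}
\pr Put $\eps=2^{-k}$ and $I=\int_\Om|E(g)|$. Let $g_0$ be the metric obtained
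from $g$ by Proposition \ref{step} (i) with $J=2k$ and $V=\Om$. For the rest of
the proof let $J=10k$, so that $\eta=\eps^{10}$. Let $l$ be the least integer
with $\vartheta^l\le\eps^9$. Then $l\le Ck$.

Starting from $V_0=\Om$, for $0\le j<l$ let $h_j$ be the perturbation given by
Proposition \ref{step} (ii) for $g_j$ and $V_j$, and set
\[
 g_{j+1}=g_j+h_j,\qquad V_{j+1}=\{p\in V_j:\ |h_j(p)|<C_1\eta\}.
\]
If $|h_j(p)|\ge C_1\eta$, then all later perturbations vanish near $p$. Hence at
every stage
\[
 |g_j-g|\le C_1\big(\eps^2+l\eta+J^{-1/2}\big)\le C_2k^{-1/2}.
\]
For $k$ large all $g_j$ are thus admissible, and the construction can be carried
out. We put $h=g_l-g$.

Let $I_j=\int_{V_j}|E(g_j)|$ and $S_j=\int_{V_j}|e(g_j)|$. Then
$I_0\le C_1\eps^{-6}I$, $S_0\le C_1\eps^2I$ and
\[
 I_{j+1}\le\vartheta I_j+C_1S_j,\qquad S_{j+1}\le S_j+C_1\eta I_j .
\]
Suppose that $j\le l$ and $I_i\le\eps^{-7}I$ for all $i<j$. For $k$ large it
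follows that $S_i\le C_1(\eps^2+l\eps^3)I\le2C_1\eps^2I$ for $i\le j$, and so
\[
 I_j\le\vartheta^jI_0+\frac{2C_1^2}{1-\vartheta}\,\eps^2I\le\eps^{-7}I .
\]
By induction these inequalities hold for all $j\le l$. In particular,
$I_l\le C\eps^2I$. On $V_j\setminus V_{j+1}$ we have $E(g_l)=E(g_{j+1})$, and
the integral of its norm over this set is at most
$C_1\eta I_j\le C_1\eps^3I$. Therefore
\[
 \int_\Om|E(g_l)|\le C\eps^2I+C_1l\eps^3I\le\eps I .
\]
Finally, $h$ is a sum of $l+1$ perturbations, each with Dirichlet integral at
most $C_1\eps^{-297}I$. Hence
$\int_\Om|\pa h|^2\le Ck^2\eps^{-297}I\le\eps^{-300}I$.\ep

We are now ready for the main result. The case $U=X$ is included, and in that
case there is no hypothesis relating $g_0$ to $T$.

\begin{theorem}\label{main}
Let $(X,g_0)$ be a smooth Lorentzian manifold of dimension $n\ge4$, let
$\Lambda\in\R$, and let $T$ be a locally integrable symmetric $(0,2)$-tensor
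field. Let $U\subseteq X$ be an open set such that $\Ein(g_0)+\Lambda g_0=T$
almost everywhere on $X\setminus U$. Then for every continuous function
$\rho:X\to(0,\infty)$ there is a GT-metric $g$ on $X$ such that
\begin{itemize}
\item[(i)] $\Ein(g)+\Lambda g=T$ on $X$ in the sense of distributions;
\item[(ii)] $|g-g_0|<\rho$ on $X$, and $g=g_0$ on $X\setminus U$;
\item[(iii)] $g$ is the limit, locally uniformly and in $W^{1,2}_\loc$, of
smooth Lorentzian metrics whose defects tend to $0$ in $L^1_\loc$.
\end{itemize}
\end{theorem}
\pr Cover $X$ by a locally finite sequence of open coordinate balls $B_i$, each
relatively compact in its chart, such that $|g_0-\ga|\le\frac18$ on $B_i$. The
open sets
\[
 \Om_i=(U\cap B_i)\setminus\bigcup_{i'<i}\overline{B_{i'}}
\]
are disjoint and cover $U$ up to a null set.

Fix $i$ and work in $\Om=\Om_i$, where $g_0$ is admissible. Let $j_0$ be a large
integer. We define perturbations $h_{i,j}$, $j\ge0$, inductively by applying
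Proposition \ref{round} to $g_0+\sum_{j'<j}h_{i,j'}$ with $k=k_j=(j_0+j)^4$.
Since
\[
 \sum_j\sup|h_{i,j}|\le C_2\sum_j(j_0+j)^{-2},
\]
we can choose $j_0$ so large that all these metrics stay within distance
$\frac14$ of $\ga$, and within distance $\frac12\inf_{B_i}\rho$ of $g_0$ in the
background norm. With $I=\int_\Om|E(g_0)|$, the $L^1$-norm of the defect after
$j$ steps is at most $2^{-(k_0+\dots+k_{j-1})}I$, and
\[
 \int_\Om|\pa h_{i,j}|^2\le2^{\,300k_j-(k_0+\dots+k_{j-1})}\,I .
\]
The exponent is asymptotic to $-j^5/5$. Hence $\sum_jh_{i,j}$ converges
uniformly and in $W^{1,2}$.

Extend all $h_{i,j}$ by zero and put $g^{(j)}=g_0+\sum_i\sum_{j'<j}h_{i,j'}$. By
local finiteness these are smooth Lorentzian metrics on $X$. They converge
locally uniformly and in $W^{1,2}_\loc$ to a GT-metric $g$ that satisfies (ii).
Outside $\bigcup_i\Om_i$ we have $E(g^{(j)})=E(g_0)=0$ almost everywhere, so
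$E(g^{(j)})\to0$ in $L^1_\loc(X)$. This is (iii), and (i) follows from Lemma
\ref{limit}.\ep

Smooth Lorentzian metrics are dense among the continuous ones in the fine
$C^0$-topology. Taking $T=0$, $\Lambda=0$ and $U=X$ we therefore obtain

\begin{cor}\label{dense}
On every manifold of dimension $n\ge4$ the vacuum GT-metrics are dense, in the
fine $C^0$-topology, in the set of all continuous Lorentzian metrics.\ep
\end{cor}

\section{Non-uniqueness, conservation laws, and association}\label{appl}

Our first application shows that every smooth vacuum spacetime can be altered
inside an arbitrarily small region.

\begin{theorem}\label{nonunique}
Let $(X,g_0)$ be a smooth vacuum spacetime of dimension $n\ge4$, and let
$V\subseteq X$ be open and non-empty.
\begin{itemize}
\item[(i)] Let $p_1$ be a point of any other smooth vacuum spacetime $(X_1,g_1)$
of the same dimension. There are vacuum GT-metrics on $X$, arbitrarily close to
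$g_0$ in the uniform norm, which equal $g_0$ outside a compact subset of $V$ and
contain an isometric copy of a neighborhood of $p_1$.
\item[(ii)] There is a vacuum GT-metric on $X$ which equals $g_0$ outside a
compact subset of $V$ and has a closed timelike curve.
\end{itemize}
\end{theorem}
\pr (i) Choose coordinates centered at $p_1$ and at a point of $V$ in which both
metrics equal $\ga$ at the origin. Let $\chi$ be a cut-off function that equals
$1$ near the closed unit ball and is supported in the open ball of radius $2$.
For small $r$ the metric $g_0+\chi(\cdot/r)(g_1-g_0)$ is Lorentzian and
uniformly close to $g_0$. It is vacuum outside the annulus $U=\{r<|p|<2r\}$, so
Theorem \ref{main} applies.

(ii) On a small ball in $V$ write $g_0=\mu-2\,Y^\flat\otimes Y^\flat/\mu(Y,Y)$,
where $\mu$ is Riemannian, $Y$ is a timelike vector field and $\flat$ refers to
$\mu$. Take a small embedded spacelike circle and extend its tangent to a
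spacelike field $Y_1$ on a neighborhood. Let $\chi$ be a cut-off function with
values in $[0,1]$, supported in that neighborhood and equal to $1$ on the
circle. The field $(1-\chi)Y+\chi Y_1$ has no zeros. Substituting it for $Y$
gives a smooth Lorentzian metric which agrees with $g_0$ outside a compact
subset of $V$ and for which the circle is timelike. The circle stays timelike
under uniformly small changes of the metric, so the claim follows from Theorem
\ref{main}.\ep

\begin{example}\rm
Apply Theorem \ref{nonunique} (i) to Minkowski space, with $V\subseteq\{t>1\}$
and $g_1$ a Schwarzschild metric. If $g$ is close enough to $\ga$, every
$g$-causal vector is timelike for $-4\,dt^2+dy^2$, so all level sets of $t$ are
Cauchy hypersurfaces. Thus $(\R^n,g)$ is a globally hyperbolic vacuum
development of the trivial data on $\{t=0\}$, and it is Minkowskian outside a
compact set. It is not isometric to Minkowski space, because it contains an open
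set on which it is smooth and has non-zero curvature.

In the same way one may interpolate between Minkowski space and the
Schwarzschild metric across a large world tube. This yields, for every real
mass, positive or negative, a vacuum GT-metric on $\R^n$ which is Schwarzschild
of that mass outside the tube.
\end{example}

\begin{example}\rm
For a GT-metric $g$ and a locally bounded tensor field $T$, the divergence
\[
 \pa_i\big(\sqrt{|\det g|}\;T^i{}_j\big)
 -\tfrac12\sqrt{|\det g|}\;T^{ik}\pa_jg_{ik}
\]
is a well-defined distribution. Einstein's equations do not force it to vanish.
Indeed, take $g_0=\ga$, $U=\{t>0\}$, $\Lambda=0$ and $T={\bf 1}_U\,dt^2$ in
Theorem \ref{main}. The resulting spacetime is Minkowskian for $t\le0$ and is
filled with dust for $t>0$. Since $g\in W^{1,2}_\loc$ and $g=\ga$ on $\{t=0\}$,
the time component of the divergence is $-\delta(t)$ plus a locally square
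integrable function. So the contracted Bianchi identity can fail for GT-metrics
even where all its terms make sense.
\end{example}

\begin{remark}\rm
Theorem \ref{main} becomes false if $g$ is required to be locally Lipschitz. On
the product of $\R$ with a torus let
$g_0=-dt^2+a(t)^2(dy^1)^2+\sum_{i\ge2}(dy^i)^2$, where $a>0$ is smooth, equals
$1-t$ for $t\le\frac12$, and is constant for $t\ge1$. This metric is flat
outside $U=\{\frac12<t<1\}$. Every sufficiently close metric that agrees with it
outside $U$ has the contracting Cauchy hypersurface $\{t=0\}$, from which there
issue future directed timelike curves of arbitrarily large length. By Hawking's
theorem for Lipschitz metrics (\cite{CGHKS}), no such metric is both vacuum and
locally Lipschitz.
\end{remark}

Finally we return to the coupled calculus of \cite{KS}. Recall that an element
of ${\cal G}^0_2(X)$ is represented by a net $(g_\eps)_{\eps\in(0,1]}$ of smooth
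tensor fields, each derivative of which is locally bounded by a power of
$1/\eps$. The relations $\approx_0$ and $\approx$ mean locally uniform and
distributional convergence of the net, respectively. The curvature of a
generalized metric is computed for each $\eps$ (\cite{KS2}).

\begin{cor}
For every continuous Lorentzian metric $g$ on $X$ there is a generalized
Lorentzian metric $G\in{\cal G}^0_2(X)$ with $G\approx_0g$ and
$\Ric(G)\approx0$. One can even arrange that $\Ric(g_\eps)\to0$ in $L^1_\loc$.
\end{cor}
\pr By Corollary \ref{dense}, Theorem \ref{main} (iii) and a diagonal argument
there are smooth Lorentzian metrics $g_j\to g$, locally uniformly, with
$\Ric(g_j)\to0$ in $L^1_\loc$. Let $(K_j)$ be a compact exhaustion of $X$ and
choose $\eps_j\searrow0$ such that $\|g_j\|_{C^j(K_j)}\le1/\eps_j$. Put
$g_\eps=g_j$ for $\eps_{j+1}<\eps\le\eps_j$, and $g_\eps=g_1$ for $\eps>\eps_1$.
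This net is moderate, and its determinant is locally bounded away from zero.\ep

Thus the vacuum equations place no restriction on the macroscopic aspect of a
metric when they are imposed in the sense of association or in the
Geroch--Traschen class. Our solutions come with no uniform bound on their first
derivatives, so there is no conflict with \cite{GW} or with Burnett's
conjecture. Inextendibility results in this class are not affected either. What
the results show is that a deterministic notion of weak solution needs more
regularity or an additional admissibility criterion. We leave open the case
$n=3$, as well as the question whether Corollary \ref{dense} holds in
$C^0\cap W^{1,p}_\loc$ for some $p>2$.

\end{document}
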